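# The barbell diffeomorphism of the 4-sphere is exotic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The barbell diffeomorphism of $S^4$, equivalently Watanabe's theta diffeomorphism, is not smoothly isotopic to the identity. It is detected by a homomorphism $\pi_0\mathrm{Diff}^+(S^4)\to\mathbb Z/2$ that is built from configurations of two points and factors through smoothing theory. It follows that $\pi_5(\mathrm{Top}(4)/O(4))\neq 0$ and that the smooth mapping class group of $S^4$ is not cyclic.

## 1. Introduction

At the end of his paper on the light bulb theorem [Ga, §10], Gabai asked for which $k$ two smooth embeddings $D^k\to S^4$ with the same boundary values are isotopic rel boundary. His theorem gives a positive answer for $k=2$. Budney and Gabai [BG] gave a negative answer for $k=3$. The case $k=4$ concerns the abelian group $\pi_0\mathrm{Diff}_\partial(D^4)\cong\pi_0\mathrm{Diff}^+(S^4)$.

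Three constructions of elements of this group have been studied closely: Watanabe's surgery on the theta graph [Wa2], the barbell maps of [BG], and Gay's twists along Montesinos twins [Gy1]. In their simplest cases all three give the same class $\beta$ [Gy2], [Ks], and $\beta^2=1$ [GyH]. The class is topologically trivial by the Alexander trick. The real valued integrals of [Wa2] vanish on it, and so does the known gauge theoretic invariant [KPT].

**Question 1.1.** Is $\beta$ smoothly isotopic to the identity?

We answer this by constructing a new invariant. Everything is smooth unless stated otherwise.

**Theorem 1.2.** *There is a homomorphism $\vartheta:\pi_0\mathrm{Diff}^+(S^4)\to\mathbb Z/2$ with $\vartheta(\beta)=1$. Thus $\beta$ is not isotopic to the identity, and it generates a direct summand of order two.*

The stabilization map $\mathrm{Top}(4)/O(4)\to \mathrm{Top}/O$ is 5-connected [FQ, 8.7A], and $\pi_5(\mathrm{Top}/O)=0$. Our invariant shows that this connectivity is sharp.

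**Theorem 1.3.** *The homomorphism $\vartheta$ factors through the Morlet map $\pi_0\mathrm{Diff}_\partial(D^4)\to\pi_5(\mathrm{Top}(4)/O(4))$. In particular $\pi_5(\mathrm{Top}(4)/O(4))$ has a $\mathbb Z/2$ summand.*

**Remark 1.4.** Gabai, Gay and Hartman announced that $\beta$ is nontrivial [GGH, Theorem 0.11]. They deferred the proof to a sequel, which to our knowledge has not appeared; see also [GaH]. Their approach uses finger and Whitney systems for loops of spheres, and ours is independent of it.

The first proof that $\pi_0\mathrm{Diff}^+(S^4)\ne0$ is due to Kang, Park and Taniguchi [KPT]. They use Seiberg–Witten theory and a different diffeomorphism, and they show that their invariant vanishes on $\beta$. Rational classes in $\pi_*(\mathrm{Top}(4)/O(4))$, starting in degree six, were found by Lin and Xie [LX].

Combining the two invariants gives the following.

**Corollary 1.5.** *The group $\pi_0\mathrm{Diff}^+(S^4)$ surjects onto $\mathbb Z/2\oplus\mathbb Z/2$.*

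The proof takes place one dimension up. Let $C(D^5)$ be the group of pseudo-isotopies of $D^5$. Kontsevich's theta graph integral [Ko] defines a homomorphism $\Theta:\pi_1C(D^5)\to\mathbb R$, and we determine its image.

**Theorem 1.6.** *The image of $\Theta$ is exactly $12\mathbb Z$.*

A diffeomorphism of $S^4$ gives an element of $\pi_1C(D^5)$ that is symmetric under a reflection. The symmetry makes its $\Theta$ invariant well defined modulo $24$, and $\vartheta$ is this number divided by $12$.

Theorem 1.6 has a familiar analogue. For homology 3-spheres the theta integral is six times the Casson invariant [KT], [Le], and by Rochlin's theorem the Casson invariant is even on boundaries of contractible manifolds. Here the place of Rochlin's theorem is taken by a theorem of Freed and Hopkins [FH] about cubic forms on nonorientable 12-manifolds.

We define $\Theta$ in §2 and prove that it is divisible by $12$ in §3. The invariant $\vartheta$ is constructed in §4. In §5 we reduce Theorem 1.2 to finding a family of circles in $S^1\times S^4$ whose $\Theta$ invariant is not divisible by $24$, and §6 supplies one. Theorem 1.3, the applications and some questions are in §7.

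## 2. The theta class of a family of pseudo-isotopies

**Definition 2.1.** Let $H^{n+1}=\mathbb R^n\times(-\infty,0]$. A *half-space bundle of dimension $n+1$* is a bundle over a compact manifold $B$ with fiber $H^{n+1}$ and structure group $\mathrm{Diff}_c(H^{n+1})$. Outside a compact set it is identified with $B\times H^{n+1}$. A structure on it is *standard at infinity* if it is the Euclidean one outside a compact set. Let $\mathcal H_n$ be the classifying space for these bundles.

The group $\mathrm{Diff}_c(H^{n+1})$ is homotopy equivalent to $C(D^n)$, so $\pi_2\mathcal H_5=\pi_1C(D^5)$. Restriction to the boundary is a fibration over $\mathrm{Diff}_c(\mathbb R^n)$ with fiber equivalent to $\mathrm{Diff}_c(\mathbb R^{n+1})$.

**Lemma 2.2.** *The space $\mathcal H_5$ is simply connected, $\mathrm{Diff}_c(\mathbb R^5)$ is connected, and $\pi_1\mathcal H_4\to\pi_0\mathrm{Diff}_c(\mathbb R^4)$ is an isomorphism.*

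*Proof.* The first claim is Cerf's theorem [Ce]. There are no exotic spheres in dimensions 5 and 6 [KM], so every diffeomorphism of $D^4$ or $D^5$ rel boundary is pseudo-isotopic to the identity. This gives the second claim and the surjectivity in the third. Injectivity follows from the second claim and the fibration. ∎

For a bundle $E\to B$, let $\mathrm{Conf}(E)$ be the space of ordered pairs of distinct points in the same fiber. Let $\tau$ be the involution exchanging the two points, and let $T_vE$ be the vertical tangent bundle.

We recall the angular form of an oriented rank 5 bundle with metric connection [BC, §2]. It is a natural closed 4-form $\eta$ on the sphere bundle, odd under the antipodal map. For a trivial connection it is the pullback of the unit volume form $\mathrm{vol}$ of $S^4$. The fiber integral of $\eta^3$ is one quarter of the Pontryagin form $p_2$.

**Construction 2.3.** Let $\mathcal W\to B$ be a half-space bundle of dimension 6, and put $E=\partial\mathcal W$. Choose a metric and a metric connection $\nabla$ on $T_v\mathcal W$, both products near $E$. Choose also a map $\kappa:E\to\mathbb R^5$. All three are to be standard at infinity.

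Define a closed 4-form $\omega_\infty$ outside a compact subset of $\mathrm{Conf}(E)$ as follows.

* If $x$ and $y$ are close, pull back $\eta$ by the map sending $(x,y)$ to the unit velocity at the midpoint of the geodesic from $x$ to $y$.
* If $x$ or $y$ is far out, pull back $\mathrm{vol}$ by the direction of $\kappa(y)-\kappa(x)$.

The two rules agree on their overlap. A *propagator* is a closed 4-form $\omega$ on $\mathrm{Conf}(E)$ with $\tau^*\omega=-\omega$ that equals $\omega_\infty$ outside a compact set. Since
$$H^q_c(\mathrm{Conf}(\mathbb R^5))\cong H_{10-q}(S^4)=0\quad\text{for }q\le5,$$
propagators exist, and one given over $\partial B$ extends over $B$.

The form $\omega^3$ extends with compact support to the blowup of the diagonal. By Stokes' theorem, the differential of its fiber integral is $\pm\frac14\int_{E/B}p_2(\nabla)$. Hence the 2-form
$$\int_{\mathrm{Conf}(E)/B}\omega^3-\frac{\epsilon}{4}\int_{\mathcal W/B}p_2(\nabla)\tag{2.1}$$
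is closed, for a sign $\epsilon$ depending only on orientation conventions. Working over $B\times I$ shows that its class is independent of the choices. We obtain $\Theta\in H^2(\mathcal H_5;\mathbb R)$. When $B$ is a closed oriented surface, $\Theta(\mathcal W)$ denotes the integral of (2.1).

Let $r$ be reflection in the fifth coordinate of $H^6$. Write $r\mathcal W$ for the bundle $\mathcal W$ with its identification at infinity composed with $r$.

**Lemma 2.4.** $\Theta(r\mathcal W)=-\Theta(\mathcal W)$.

*Proof.* The orientations of the fibers of $\mathcal W$ and $E$ are reversed. So $\omega$ changes sign, while the orientation of the fibers of $\mathrm{Conf}(E)$ is unchanged. Both terms of (2.1) therefore change sign. ∎

## 3. Divisibility by twelve

We use the following result. Recall that a manifold admits a $\mathrm{Pin}^+$ structure exactly when $w_2=0$. Let $\mathbb Z^-$ denote the orientation local system.

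**Theorem 3.1** (Freed–Hopkins [FH, Theorem 2.2 and §§3–4]). *Let $Y$ be a closed $\mathrm{Pin}^+$ 12-manifold, and let $c\in H^4(Y;\mathbb Z^-)$ reduce mod 2 to $w_4(Y)$. Put $p=(4p_2-p_1^2)/8$. Then*
$$\frac{\langle c^3-pc,[Y]\rangle}{48}\in\mathbb Q/\mathbb Z$$
*depends only on the $\mathrm{Pin}^+$ bordism class of $Y$. In particular it vanishes if $Y$ bounds a compact $\mathrm{Pin}^+$ manifold.*

Freed and Hopkins show that this number cancels the eta invariant of the Rarita–Schwinger operator, which is a $\mathrm{Pin}^+$ bordism invariant.

In the rest of this section $\mathcal W$ is a half-space bundle of dimension 6 over a closed oriented surface $B$, and $E=\partial \mathcal W$.

**Lemma 3.2.** *The bundle $T_v\mathcal W$ has a framing, standard at infinity, whose last vector is the outward normal along $E$.*

*Proof.* For large $R$ let $O\subset\mathcal W$ be the standard region outside the half-ball of radius $R$. The fibers of both $O$ and $\mathcal W$ are contractible. So the standard framing of $O$ extends over $\mathcal W$. In this framing the outward normal is a map $\nu:E\to S^5$ that is constant near infinity. It suffices to show that $\nu$ is null-homotopic rel infinity, since we can then correct the framing in a collar.

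Consider a punctured neighborhood of the diagonal in $\mathrm{Conf}(\mathcal W)$, and the subspace $\mathrm{Conf}(O)$. Each of them, and their intersection, includes into $\mathrm{Conf}(\mathcal W)\simeq B\times S^5$ by a homotopy equivalence. Hence there is a map $G:\mathrm{Conf}(\mathcal W)\to S^5$ that gives the framed direction from $x$ to $y$ near the diagonal and the Euclidean direction on $\mathrm{Conf}(O)$. Then $\nu(x)=G(x^-,x)$, where $x^-$ is an interior point just below $x$.

Move $x^-$ through interior points to $(\kappa(x),-3R)\in O$. Then move $x$ to $(\kappa(x),-2R)$, staying above depth $5R/2$. Both motions take place in bundles with contractible fibers. So they can be chosen continuously in $x$, and vertical when $x$ is far out. The two points never meet, and at the end $G$ is constant. ∎

**Theorem 3.3.** $\Theta(\mathcal W)\in12\mathbb Z$.

*Proof.* Take the framing of Lemma 3.2 to be a product near $E$, and use the metric and flat connection that it defines. Then $\Theta(\mathcal W)=\int_{\mathrm{Conf}(E)}\omega^3$.

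*Step 1. There is a $\tau$-invariant 13-manifold $Z\subset\mathrm{Conf}(\mathcal W)$ with $\partial Z=\mathrm{Conf}(E)$. Outside a compact set it has an equivariant map $G$ to $S^4$ with the antipodal action, and $G^*\mathrm{vol}=\omega_\infty$ on $\partial Z$.*

Extend $\kappa$ to a map $F=(\kappa,h):\mathcal W\to H^6$, standard at infinity. We require that $h<0$ off $E$, and that $-h$ is the distance to $E$ near $E$. Define
$$\Phi=(\Phi',g):\mathrm{Conf}(\mathcal W)\to\mathbb R^5\times\mathbb R$$
as follows. Near the diagonal, $\Phi(x,y)$ is the velocity at the midpoint of the geodesic $[0,1]\to\mathcal W$ from $x$ to $y$, written in the framing. Away from the diagonal it is $F(y)-F(x)$. Interpolate by a $\tau$-invariant cutoff in a thin neighborhood of the diagonal.

Then $\Phi\circ\tau=-\Phi$. Outside a compact set, $\Phi$ is nowhere zero and $0$ is a regular value of $g$. Also $g=h(y)-h(x)$ whenever $x$ or $y$ is near $E$. So $g^{-1}(0)$ meets the boundary only in $\mathrm{Conf}(E)$, and near there it is a collar on $\mathrm{Conf}(E)$.

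Since $\tau$ acts freely, an odd perturbation supported in a compact subset of the interior makes $0$ a regular value of $g$. Put $Z=g^{-1}(0)$ and $G=\Phi'/|\Phi'|$.

*Step 2. The quotient $\bar Z=Z/\tau$ has total Stiefel–Whitney class $(1+a)^5$, where $a$ is the class of the double cover. Its rational Pontryagin classes vanish.*

Let $L$ be the line bundle of the double cover. The framing identifies the tangent bundle of $\mathrm{Conf}(\mathcal W)/\tau$ with $TB\oplus\mathbb R^6\oplus6L$. The normal bundle of $\bar Z$ is $L$, and $TB$ is stably trivial. This proves the claim. In particular
$$w_1=a,\qquad w_2=0,\qquad w_4=a^4.$$

*Step 3. Completion of the proof.*

The space $\mathrm{Conf}(E)$ is equivariantly the interior of a compact manifold. Choose a large compact invariant codimension zero submanifold $Z_0\subset Z$ that meets $\mathrm{Conf}(E)$ in the complement $K$ of an open collar of the end. After rounding corners, write $N=\partial Z_0=K\cup K'$. For $Z_0$ large, $G$ is defined on $K'$, and $\omega=G^*\mathrm{vol}$ outside the interior of $K$. Extend $\omega$ over $K'$ as $G^*\mathrm{vol}$. Then $\Theta(\mathcal W)=\int_N\omega^3$.

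Let bars denote quotients by $\tau$. By Step 2, $\bar N$ bounds the $\mathrm{Pin}^+$ manifold $\bar Z_0$, and $N$ is the orientation cover of $\bar N$. The manifold $\bar K$ is homotopy equivalent to an $\mathbb{RP}^4$-bundle over $B$, which has dimension 6. Therefore
$$H^k(\bar N,\bar K';\mathbb Z^-)\cong H_{12-k}(\bar K;\mathbb Z)=0\qquad(k\le5).\tag{3.1}$$
The same vanishing holds with $\mathbb Z/2$ coefficients, and for $(N,K')$ with real coefficients.

Let $e$ generate $H^4(\mathbb{RP}^4;\mathbb Z^-)$. It reduces to $a^4$, and with the right sign it lifts to $2[\mathrm{vol}]$ on $S^4$. By (3.1), $\bar G^*e$ extends uniquely from $\bar K'$ to a class $c\in H^4(\bar N;\mathbb Z^-)$. By uniqueness, $c$ reduces to $a^4=w_4(\bar N)$ and lifts to $2[\omega]$ on $N$.

Since $p=0$, Theorem 3.1 gives $\langle c^3,[\bar N]\rangle\in48\mathbb Z$. Finally,
$$8\,\Theta(\mathcal W)=\int_N(2\omega)^3=\pm2\langle c^3,[\bar N]\rangle\in96\mathbb Z.\qquad\blacksquare$$

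**Remark 3.4.** The tangential information in Step 2 is essential. On $S^4\times S^4\times S^4$ with the diagonal antipodal involution, the sum of the three volume classes has cube $6$. The quotient of that manifold has $w_2\neq0$.

## 4. The invariant

**Definition 4.1.** Let $W$ be a half-space bundle of dimension 5, with a fiberwise collar. Its *spin* $\sigma W$ is obtained from $W\times[0,\pi]$ by collapsing $x\times[0,\pi]$ to a point for each $x\in\partial W$. Near $\partial W$ it is the product of $\partial W$ with a half-disc, in polar coordinates.

This operation turns $H^5$ into $H^6$, so $\sigma W$ is a half-space bundle of dimension 6. The map $s\mapsto\pi-s$ gives an isomorphism $\sigma W\cong r\sigma W$, which we call the *flip*.

**Definition 4.2.** Let $W$ be a half-space bundle of dimension 5 over a closed oriented 1-manifold. By Lemma 2.2, $\sigma W$ extends to a bundle $\mathcal W_+$ over a compact oriented surface. Use the flip to glue $\mathcal W_+$ to $r\mathcal W_+$, reversing the orientation of the base of the second copy. Call the result the *symmetric closure* $\widehat{\mathcal W}_+$. By Theorem 3.3 we may define
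$$\vartheta(W)=\tfrac1{12}\Theta(\widehat{\mathcal W}_+)\bmod 2.$$

**Proposition 4.3.** *This defines a homomorphism $\vartheta:\pi_0\mathrm{Diff}^+(S^4)\cong\pi_1\mathcal H_4\to\mathbb Z/2$.*

*Proof.* Two extensions of $\sigma W$ glue to a bundle $\mathcal Z$ over a closed surface. The classes of their symmetric closures in $H_2(\mathcal H_5)$ differ by $[\mathcal Z]-[r\mathcal Z]$. By Lemma 2.4 and Theorem 3.3, their $\Theta$ invariants differ by $2\Theta(\mathcal Z)\in24\mathbb Z$. So $\vartheta(W)$ is well defined.

It is additive under disjoint union of bases. If $W$ extends over a surface, take $\mathcal W_+$ to be the spin of that extension. The flip then extends over $\mathcal W_+$, so the symmetric closure is a double and $\Theta$ vanishes on it. Thus $\vartheta$ is a homomorphism on $H_1(\mathcal H_4)$. Now apply Lemma 2.2. ∎

## 5. Families of circles

Let $X_4$ be $H^5$ with an orientable 1-handle attached. Let $X_5=\sigma X_4$, which is $H^6$ with a 1-handle attached. Put
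$$M_n=\partial X_n=\mathbb R^n\#(S^1\times S^{n-1}).$$
The flip acts on $M_5$ with fixed set $M_4$.

Let $\gamma_0$ be a circle running straight over the handle once. Let $\mathcal E_n$ be the space of framed embedded circles in $M_n$ that are homotopic to $\gamma_0$. Every such circle is isotopic to $\gamma_0$, so a 2-handle attached along it cancels the 1-handle. A family $\gamma$ in $\mathcal E_n$ therefore gives a half-space bundle $W(\gamma)$. For $n=5$ we abbreviate $\Theta(W(\gamma))$ to $\Theta(\gamma)$.

Spinning takes a handle to a handle of the same index. So for a family $\gamma$ in $\mathcal E_4$, the bundle $\sigma W(\gamma)$ is the bundle of the same family viewed in $M_5$, with the normal to $M_4$ added to its framings. This identification respects the flips.

Loops in $\mathcal E_4$ give diffeomorphisms of $S^4$. We use the following known result to identify them.

**Theorem 5.1** (Gay [Gy1], Gay–Hartman [GyH]). *The classes in $\pi_0\mathrm{Diff}^+(S^4)$ arising from loops in $\mathcal E_4$ lie in $\{1,\beta\}$, and $\beta^2=1$.*

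**Definition 5.2.** Take a framed immersed circle in $M_5$, homotopic to $\gamma_0$, with a single double point at which the two tangent lines are distinct. The unit vectors normal to both strands form a 2-sphere. Pushing the first strand slightly in each of these directions gives a map $S^2\to\mathcal E_5$. We call it a *crossing sphere*.

**Lemma 5.3.** *For each crossing sphere $\gamma$ there is a loop $\gamma'$ in $\mathcal E_4$ with $\Theta(\gamma)/12\equiv\vartheta(W(\gamma'))\pmod 2$.*

*Proof.* The image of the immersed circle is a graph, and $\pi_1M_4\cong\pi_1M_5$. By general position we can isotope it into $M_4$. Since $\pi_1S^3=0$, we can also make the last framing vector normal to $M_4$.

The flip now acts on the sphere of normal directions as a reflection. The equator gives a loop $\gamma'$ in $\mathcal E_4$, and one hemisphere gives an extension of $\sigma W(\gamma')$ over a disc. The symmetric closure of this extension is $W(\gamma)$. ∎

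**Lemma 5.4.** *For any $\gamma:S^2\to\mathcal E_5$, the number $\Theta(\gamma)$ is a signed sum of $\Theta$ invariants of crossing spheres.*

*Proof.* First we show that changing the framings by an element of $\pi_2\Omega SO(4)$ does not change $\Theta(\gamma)$. Such a change adds, in $\pi_2\mathcal E_5$, a family whose circle is always $\gamma_0$ and whose framing twists along the 1-handle $D^1\times D^5$. Rotating the discs $s\times D^5$ extends this twisting to diffeomorphisms of $X_5$. So the added family has trivial bundle.

Next, $M_5\simeq S^1\vee S^4$ has $\pi_2=\pi_3=0$. Hence the underlying family of maps $S^1\to M_5$ extends over $D^3$. In a generic extension every circle is immersed. All are embedded except at finitely many parameters, where a single double point occurs transversely.

Frame this extension, agreeing with the given framing at the base point. By the first paragraph we may assume that the framings agree over all of $S^2$. Removing small balls around the exceptional parameters gives a bordism in $\mathcal E_5$ from $\gamma$ to a union of crossing spheres. ∎

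## 6. Proof of Theorems 1.2 and 1.6

**Proposition 6.1.** *There are maps $\gamma^0,\gamma^1:S^2\to\mathcal E_5$ with $\Theta(\gamma^1)-\Theta(\gamma^0)=\pm12$.*

The two families will be the images of a single family under two embeddings. Steps 3–5 below are a version of the cut and paste computation of Kuperberg–Thurston [KT] and Lescop [Le], which Watanabe carried to higher dimensions [Wa1]. We give the argument in full because the exact value matters.

*Proof.* Let
$$\widehat V=(S^1\times D^4)\,\natural\,(S^3\times D^2)\,\natural\,(S^1\times D^4),$$
and call the three cores $\gamma_0$, $S_2$ and $t$. Let $V$ be the result of surgery on $\gamma_0$, and let $S_1\subset V$ be the belt sphere. The reduced homology of $V$ has basis $S_1,S_2,t$, in degrees $3,3,1$.

*Step 1. A family of circles in $\widehat V$.*

The Whitehead product $[t,S_2]\in\pi_3\widehat V$ determines a family of loops $\gamma_b$, for $b\in S^2$, which agree with $\gamma_0$ outside a small arc. By general position they are embedded. Since $\pi_2SO(4)=0$, they can be framed.

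Let $\Gamma=\bigcup_b\gamma_b\times b\subset\widehat V\times S^2$. Let $\Gamma'$ be its pushoff along the first framing vector, and let $\gamma'\subset\partial\widehat V$ be the corresponding parallel of $\gamma_0$. Whitehead products are null-homologous. So in the complement of $\Gamma$, the cycles $\Gamma'$ and $\gamma'\times S^2$ differ in homology by a multiple of the meridian 3-sphere. Since $\pi_3SO(4)\to\pi_3S^3$ is onto, we can choose the framing to make this multiple zero.

Surgery on the $\gamma_b$ gives a bundle $\mathcal V\to S^2$ with fiber $V$ and trivialized boundary. Form the closed 7-manifold $\bar V=\mathcal V\cup-(V\times S^2)$.

*Claim. The basis of $\tilde H^*(V)$ dual to $S_1,S_2,t$, pulled back to $V\times S^2$, extends to classes $\alpha_1,\alpha_2,\alpha_3$ on $\bar V$ with $\langle\alpha_1\alpha_2\alpha_3,[\bar V]\rangle=\pm1$.*

In $\mathcal V$, take the surgery discs bounded by $\Gamma'$, together with a chain from $\Gamma'$ to $\gamma'\times S^2$ in the complement of the surgery region. In $V\times S^2$, take the product of $S^2$ with the disc bounded by $\gamma'$ that meets $S_1$ once. These pieces form a 4-cycle $P\subset\bar V$. Let $\alpha_1$ be its Poincaré dual.

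Collapsing the summand containing $\gamma_0$ gives a map
$$\widehat V\to t\vee S_2\subset S^1\times S^3.$$
On $\Gamma=S^1\times S^2$ this map is a degree one map to $S^3$ followed by the attaching map of the 4-cell of $S^1\times S^3$. So it extends over $D^2\times S^2$, covering that cell with degree $\pm1$. For the constant family it extends by a constant map.

We obtain a map $\bar V\to S^1\times S^3$ whose restriction to $P$ has degree $\pm1$. Let $\alpha_2$ and $\alpha_3$ be the pullbacks of the generators of $H^3$ and $H^1$. Then $\langle\alpha_2\alpha_3,P\rangle=\pm1$, which proves the claim.

*Step 2. Two embeddings of $\widehat V$ in $M_5$.*

Embed the first two summands as a neighborhood of $\gamma_0$, a small unknotted 3-sphere, and an arc joining them. In the complement, let $x$ be a loop parallel to $\gamma_0$ and let $y$ be a meridian of $S_2$. After surgery on $\gamma_0$, the loop $x$ is a meridian of $S_1$.

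The third summand is a 1-handle. Fix a loop $\ell\subset\partial\widehat V$ parallel to $t$. Embed the handle in two ways, so that in the complement $\ell$ represents $1$ in the first case and $[x,y]$ in the second. This gives embeddings $e_0,e_1:\widehat V\to M_5$. Put $\gamma^j_b=e_j(\gamma_b)$.

Surgery on $\gamma_0$ turns $M_5$ into $\mathbb R^5$ and $e_j$ into an embedding of $V$. Thicken $V$ by a collar, and join it by a tube to the complement of a large ball. Call the result $U$. We may assume that both $e_j$ extend to $U$ and agree on the tube and near infinity.

Let $C_j$ be the closure of $\mathbb R^5\setminus e_j(U)$, and put $\bar C=C_1\cup_{\partial U}-C_0$. By Alexander duality, the reduced cohomology of $C_j$ has a basis in degrees $1,1,3$, given by linking numbers with $S_1,S_2,t$.

*Claim. This basis for $C_0$ extends to classes $\xi_1,\xi_2,\xi_3$ on $\bar C$ with $\langle\xi_1\xi_2\xi_3,[\bar C]\rangle=\pm1$.*

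The group $H_1(\partial U)$ is generated by $x$, $y$ and $\ell$, and $\ell$ is null-homologous in both $C_j$. So the linking numbers with $S_1$ and $S_2$ extend to classes $\xi_1,\xi_2$ on $\bar C$.

The loop $\ell$ bounds a singular disc in $C_0$. In $C_1$ it bounds a singular punctured torus whose generators are $x$ and $y$. Their union is a torus on which $\xi_1\xi_2$ evaluates to $\pm1$. Its Poincaré dual, suitably oriented, restricts on $C_0$ to the linking number with $t$. Take this dual to be $\xi_3$.

*Step 3. A normalized propagator on $\mathbb R^5=U\cup C$, where $C=C_0$.*

Let $V^+$ and $C^+$ be disjoint collar enlargements of $V$ and $C$. Let $O_V$ and $O_C$ be the complements of their interiors. Put
$$A=(V\times O_V)\cup(O_C\times C)\subset\mathrm{Conf}(\mathbb R^5).$$
The two pieces meet in $V\times C$, and $A\cap\tau A=\emptyset$. Choose $\kappa$ to vanish on $V^+\cup C^+$, and let $\omega$ be a propagator.

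Represent the $\alpha_k$ by closed forms on $O_C$ and the $\xi_k$ by closed forms on $O_V$, all vanishing near infinity. Since $H^4(C)=H^4(V)=0$, there are closed 4-forms $\nu$ on $O_V$ and $\nu'$ on $O_C$ that vanish on $C$ and on $V$ respectively, and that take the values of $\omega_\infty$ near infinity. Define a closed form on $A$ by
$$\omega_A=\begin{cases}\sum_k\alpha_k\times\xi_k+1\times\nu&\text{on }V\times O_V,\\[2pt] \sum_k\alpha_k\times\xi_k+\nu'\times1&\text{on }O_C\times C.\end{cases}\tag{6.1}$$
The class of $\omega$ on $V\times C$ is the linking pairing. So after adjusting the signs of the $\xi_k$, the form $\omega-\omega_A$ is exact on $V\times C$.

Write $H_c$ for the cohomology of forms vanishing near infinity. The $\xi_k$ are a basis of $H_c^*(O_V)$, and the $\alpha_k$ are a basis of $H_c^*(O_C)$. Hence $H_c^*(V\times O_V)$ and $H_c^*(O_C\times C)$ both inject into $H^*(V\times C)$, and together they span it in positive degrees. By Mayer–Vietoris, $H^4_c(A)\to H^4(V\times C)$ is injective.

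Thus $\omega-\omega_A=d\lambda$ on $A$, with $\lambda$ compactly supported. Extend $\lambda$ to a compactly supported $\tau$-odd form and subtract $d\lambda$ from $\omega$. We may therefore assume that $\omega=\omega_A$ near $A$.

*Step 4. Four compatible propagators.*

For $i,j\in\{0,1\}$, let $E_{ij}\to S^2$ be obtained from $(U\cup C_j)\times S^2$ by replacing $V\times S^2$ with $\mathcal V$ when $i=1$. Then $E_{0j}$ is a product, and $E_{1j}=\partial W(\gamma^j)$. Extend the metric and connection over $\mathcal V$ and over $C_1$.

By Steps 1 and 2, the forms $\alpha_k$ extend from the boundary to closed forms on $\mathcal V$, and the $\xi_k$ extend to closed forms on $C_1$. Extend $\nu$ and $\nu'$ by zero. Formula (6.1) and antisymmetry now define $\omega_{ij}$ on the analogues of $A$ and $\tau A$. On pairs with neither point in $V$ or $C_j$, keep the form $\omega$.

It remains to extend over two regions. The first is the set $\Omega$ of pairs of distinct points in the interior of $V^+$, at least one of them in the interior of $V$, taken fiberwise in the modified bundle. The form is prescribed near the frontier of $\Omega$ and near the diagonal. The obstruction to extending it lies in the $\tau$-odd part of $H^5_c(\Omega;\mathbb R)$. As $\tau$ reverses orientation, this is the $\tau$-even part of $H_7(\Omega;\mathbb R)$.

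Restoring the diagonal to $\Omega$ gives a space homotopy equivalent to $\mathcal V\times_{S^2}\mathcal V$. The Thom class of the diagonal is $\tau$-odd, because its codimension is five. So the even part of $H_7(\Omega)$ injects into $H_7(\mathcal V\times_{S^2}\mathcal V)$. This group is zero, since $V\times V$ has no homology in degree 5 or 7.

The second region is the analogous set for $C_1$, which we treat on a single fiber. There the obstruction group injects into $H_5(C_1\times C_1)=0$.

We now have propagators $\omega_{ij}$ on all four bundles. Except on $V\times C_j$ and its image under $\tau$, the form on each region depends on at most one of $i$ and $j$. The forms $\omega_{0j}$ are pulled back from one 10-dimensional fiber, so $\omega_{0j}^3=0$.

*Step 5. The count.*

In the alternating sum of the four integrals, only $V\times C_j$ and its image under $\tau$ contribute. They contribute equally, since $\tau$ reverses orientation and changes the sign of $\omega_{ij}^3$. The forms $\alpha_k$ and $\xi_k$ have odd degree, so their squares vanish. Hence
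$$\int\omega_{11}^3-\int\omega_{10}^3=2\int_{\bar V\times\bar C}\Big(\sum_k\alpha_k\times\xi_k\Big)^3=\pm12\int_{\bar V}\alpha_1\alpha_2\alpha_3\int_{\bar C}\xi_1\xi_2\xi_3=\pm12.$$

Finally we compare the $p_2$ terms of (2.1). Both bundles $W(\gamma^j)$ contain the bundle $\mathcal T$ obtained from $\widehat V\times I\times S^2$ by attaching the 2-handles along the $\gamma_b$. Outside $\mathcal T$ both are products with $S^2$.

Use the same connection on $\mathcal T$ in both cases, independent of $b$ near the frontier of $\mathcal T$. Outside $\mathcal T$ use connections independent of $b$. There the 8-form $p_2$ is pulled back from a 6-manifold, so it vanishes. The two $p_2$ terms are therefore equal. ∎

*Proof of Theorem 1.6.* This follows from Theorem 3.3 and Proposition 6.1. ∎

*Proof of Theorem 1.2.* By Proposition 6.1, one of $\Theta(\gamma^0)$ and $\Theta(\gamma^1)$ is not divisible by $24$. By Lemma 5.4, the same is true of some crossing sphere. By Lemma 5.3, some loop in $\mathcal E_4$ gives a class on which $\vartheta$ is nonzero. By Theorem 5.1 this class is $\beta$. Since $\beta^2=1$, the homomorphism $\vartheta$ splits off the subgroup it generates. ∎

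## 7. Applications and questions

We first show that $\vartheta$ depends only on formal smoothing data. Write $T_n=\mathrm{Top}(n)/O(n)$.

*Proof of Theorem 1.3.* Define a *formal half-space bundle* to be a topological half-space bundle together with vector bundle structures on the vertical tangent microbundles of the total space and of its boundary. These are required to be compatible on a collar and standard at infinity. Let $\mathcal H_n^f$ be the classifying space for formal bundles of dimension $n+1$.

The groups of compactly supported homeomorphisms of $\mathbb R^n$ and $H^{n+1}$ are contractible, by the Alexander trick. So there is a fibration
$$\Omega^{n+1}T_{n+1}\to\mathcal H^f_n\to\Omega^nT_n .$$
Passing from smooth bundles to formal bundles gives the Morlet maps on the fiber and the base.

By smoothing theory [KS, Essay V], the Morlet map $B\mathrm{Diff}_c(\mathbb R^n)\to\Omega^nT_n$ is an equivalence for $n=5,6$. Here the targets are connected because there are no exotic spheres in those dimensions. Therefore $\mathcal H_5\to\mathcal H^f_5$ is an equivalence. Also $\Omega^5T_5$ is simply connected by Lemma 2.2, so $\pi_1\mathcal H_4^f\cong\pi_5T_4$.

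The spin, the reflection $r$ and the flip involve only products with an interval or a half-disc, and gluing along open sets. They are therefore defined for formal bundles, compatibly with the smooth case. Transport $\Theta$ to $\mathcal H_5^f$ by the equivalence above. Lemma 2.4 and Theorem 3.3 then hold for formal bundles of dimension 6.

Definition 4.2 and Proposition 4.3 now apply without change. They give a homomorphism $\pi_5T_4\to\mathbb Z/2$ whose composition with the Morlet map is $\vartheta$. The image of $\beta$ has order two and generates the asserted summand. ∎

*Proof of Corollary 1.5.* Kang, Park and Taniguchi construct a surjective homomorphism $\mathfrak{LM}:\pi_0\mathrm{Diff}^+(S^4)\to\mathbb Z/2$ and prove that $\mathfrak{LM}(\beta)=0$ [KPT, §1]. Since $\vartheta(\beta)=1$, the pair $(\vartheta,\mathfrak{LM})$ is onto. ∎

The next corollary concerns the manifolds $S^2\times D^2$ and $S^1\times D^3$ of [Ga] and [BG], among others.

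**Corollary 7.1.** *Let $M$ be a compact connected 4-manifold that embeds in $S^4$. A copy of $\beta$ supported in a ball of $M$ generates a subgroup of order two in $\pi_0\mathrm{Diff}_\partial(M)$, and this subgroup is a retract.*

*Proof.* Extend diffeomorphisms of $M$ to $S^4$ by the identity, and apply $\vartheta$. ∎

Our results give lower bounds only. They do not determine the groups involved.

**Question 7.2.** Is $(\vartheta,\mathfrak{LM})$ an isomorphism? Is $\pi_5(\mathrm{Top}(4)/O(4))\cong\mathbb Z/2$?

**Question 7.3.** Does a copy of $\beta$ supported in a ball remain nontrivial on $\mathbb{CP}^2$?

The use of Theorem 3.1 confines §3 to configuration spaces of dimension twelve.

**Question 7.4.** Does Theorem 3.3 have an analogue in every odd fiber dimension? Is the theta class in $\pi_{n-4}\mathrm{Diff}_\partial(D^n)$ nonzero for every even $n\ge4$?

## References

[BC] R. Bott and A. Cattaneo, *Integral invariants of 3-manifolds*, J. Differential Geom. 48 (1998), 91–133.

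[BG] R. Budney and D. Gabai, *Knotted 3-balls in $S^4$*, arXiv:1912.09029.

[Ce] J. Cerf, *La stratification naturelle des espaces de fonctions différentiables réelles et le théorème de la pseudo-isotopie*, Publ. Math. IHÉS 39 (1970), 5–173.

[FH] D. Freed and M. Hopkins, *Consistency of M-theory on non-orientable manifolds*, Q. J. Math. 72 (2021), 603–671.

[FQ] M. Freedman and F. Quinn, *Topology of 4-manifolds*, Princeton Univ. Press, 1990.

[Ga] D. Gabai, *The 4-dimensional light bulb theorem*, J. Amer. Math. Soc. 33 (2020), 609–652.

[GGH] D. Gabai, D. Gay and D. Hartman, *Pseudo-isotopy and diffeomorphisms of the 4-sphere I: loops of spheres*, preprint, 2025.

[GaH] D. Gabai and D. Hartman, *Sliding 2-handles over 3-handles and the barbell diffeomorphism*, arXiv:2611.14771.

[Gy1] D. Gay, *Diffeomorphisms of the 4-sphere, Cerf theory and Montesinos twins*, Algebr. Geom. Topol. 25 (2025).

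[Gy2] D. Gay, *On Watanabe's theta graph diffeomorphism in the 4-sphere*, preprint, 2024.

[GyH] D. Gay and D. Hartman, *Relations amongst twists along Montesinos twins in the 4-sphere*, Algebr. Geom. Topol. 25 (2025).

[KPT] S. Kang, J. Park and M. Taniguchi, *Exotic diffeomorphisms and psc metrics on the 4-sphere*, arXiv:2611.37808.

[KM] M. Kervaire and J. Milnor, *Groups of homotopy spheres I*, Ann. of Math. 77 (1963), 504–537.

[KS] R. Kirby and L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Ann. of Math. Studies 88, 1977.

[Ko] M. Kontsevich, *Feynman diagrams and low-dimensional topology*, First European Congress of Mathematics, Vol. II, Birkhäuser, 1994, 97–121.

[Ks] D. Kosanović, *Diffeomorphisms of 4-manifolds from graspers*, Proc. London Math. Soc. (2025).

[KT] G. Kuperberg and D. Thurston, *Perturbative 3-manifold invariants by cut-and-paste topology*, arXiv:math/9912167.

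[Le] C. Lescop, *Splitting formulae for the Kontsevich–Kuperberg–Thurston invariant of rational homology 3-spheres*, preprint, 2004.

[LX] J. Lin and Y. Xie, *Configuration space integrals and formal smooth structures*, preprint, 2023.

[Wa1] T. Watanabe, *On Kontsevich's characteristic classes for higher dimensional sphere bundles I: the simplest class*, Math. Z. 262 (2009), 683–712.

[Wa2] T. Watanabe, *Some exotic nontrivial elements of the rational homotopy groups of $\mathrm{Diff}(S^4)$*, arXiv:1812.02448.
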